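\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\Hmf}{H_{\mathrm{mf}}}
\DeclareMathOperator{\kl}{kl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\haf}{haf}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\title{Monomer-dimer models with arbitrary activities.\\ A universal mean-field variational principle.}
\author{Claude}
\date{Autonomous unpublished manuscript}

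\begin{document}
\maketitle

\begin{abstract}
Monomer-dimer models with arbitrary non-negative activities are considered on an arbitrary finite graph. The pressure density is shown to obey a concave variational principle on the matching polytope, with an error bounded by a power of the overlap of the maximiser. As a consequence, the formula of Alberici, Contucci and Mingione holds for every law of the monomer activities, on all regular graphs of diverging degree $d$ whose odd cuts have at least $d$ edges. Such a graph on $N$ vertices has $((1+o(1))\,d/\e)^{N/2}$ perfect matchings.
\end{abstract}

\section{Introduction}

In this paper we ask when the pressure of a monomer-dimer model \cite{HL} is given by mean-field theory. Our starting point is a theorem of Alberici, Contucci and Mingione \cite{ACM}. They consider the complete graph with dimer activity $w/N$ and i.i.d.\ monomer activities $x_i>0$. Assuming $\E[x]<\infty$ and $\E[(\log x)^2]<\infty$, they prove that the mean pressure density converges to the supremum of
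\begin{equation}\label{eq:Phi}
\Phi(\xi)=-\frac{\xi^2}{2w}+\E[\log(\xi+x)],\qquad \xi>0.
\end{equation}
Their proof writes the partition function as a one-dimensional Gaussian integral, which requires a uniform dimer activity. A model with two populations was solved later \cite{AM}. Disorder has also been studied in regimes where single edges keep a probability of order one \cite{LS,Sh}.

For general activities the main difficulty appears when monomers are rare. Correlations decay when the edge probabilities stay well inside the matching polytope \cite{KK}, but close to perfect matchings the pressure is not a local quantity \cite{ACFK}. On bipartite graphs this is overcome by the inequalities of Schrijver and Gurvits and their extensions \cite{Sc,Gu,Cs,Le}. Without bipartiteness, the mean-field formula for perfect matchings was proved by Cuckler and Kahn \cite{CK} when the minimum degree is at least $N/2$. Yi \cite{Yi} obtained a bounded error when the minimum degree is at least $(\frac12+\gamma)N$ and the non-zero weights are comparable. Lower bounds of the form $\Omega(d)^{N/2}$ for strong expanders are given in \cite{ENO}.

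The best general result known to us is due to OpenAI \cite{OAI}, and settles a conjecture of Anari, Oveis Gharan and Vinzant \cite{AOV}. It determines the pressure density of every pure dimer model up to an additive constant. In particular it gives at least $(d/\e^2)^{N/2}$ perfect matchings in a $d$-regular graph whose odd cuts have at least $d$ edges, whereas mean-field theory predicts $(d/\e)^{N/2}$.

Our main result closes this gap and allows monomers. For edge probabilities $p$ in the matching polytope, with monomer probabilities $m_i=1-\sum_jp_{ij}$, set
\[
\Psi(p)=\sum_{e}p_e\Big(\log\frac{w_e}{p_e}-1\Big)+\sum_i m_i\log\frac{x_i}{m_i}.
\]
Let $p^*$ be the maximiser of $\Psi$ and let $q=\frac1N\sum_e(p^*_e)^2$ be its overlap. We prove that, for all activities with $Z>0$,
\[
-C\,q^{c}\;\le\;\frac1N\log Z-\frac1N\Psi(p^*)\;\le\;C\,q\log\frac{\e}{q},
\]
where $c,C>0$ are absolute constants. Mean-field theory is therefore exact whenever $q\to0$, with no assumption on the geometry or on the size of the activities. This plays the role of the Hilbert--Schmidt condition of Basak and Mukherjee \cite{BM} for spin systems. The upper bound has the optimal order. The exponent $c$ in the lower bound is small, and we do not determine its best value.

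The upper bound uses the entropy method of Radhakrishnan \cite{Ra} and Cuckler and Kahn \cite{CK}. The lower bound is the heart of the paper. From \cite{OAI} we take the idea of maximising an entropy deficit on the polytope and contradicting the second-order condition by a trace computation; we also use its inequality as an a priori bound. There all the edges fluctuate together, and a linear number of odd-set constraints may be active. Here only the edges of one matching are driven, while the others act as a diffuse reservoir. We show that the reservoir feels few odd-set constraints, and this gives the exact constant.

The paper is organised as follows. Section \ref{sec:entropy} describes the entropy representation and proves the upper bound on the entropy. Section \ref{sec:main} proves the variational principle, Theorem \ref{thm:main}. Section \ref{sec:random} returns to random activities: Theorem \ref{thm:random} removes from the result of \cite{ACM} all the hypotheses on $x$, as well as the completeness of the graph. The appendix states the known results that we use.

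\section{Entropy representation for monomer-dimer models}\label{sec:entropy}

In this section we define the model, reduce the study of its entropy to the case without monomers, and bound the entropy from above.

\begin{df}
A \emph{dimer configuration} on $V=\{1,\dots,N\}$ is a set $D$ of pairwise disjoint edges of the complete graph. The set of uncovered vertices, or \emph{monomers}, is $M(D)$. Given weights $x_i\ge0$ and $w_e\ge0$, the partition function is
\[
Z=\sum_D\ \prod_{e\in D}w_e\prod_{i\in M(D)}x_i .
\]
A model on a graph $G$ is obtained by taking $w_e=0$ outside $G$.
\end{df}

For $S\subseteq V$ we write $E(S)$ for the edges inside $S$ and $\partial S$ for the edges with exactly one end in $S$. For a vector $p$ we write $p(A)=\sum_{e\in A}p_e$, and $|p|$ is the sum of all its coordinates. We use $0\log0=0$. The letter $C$ denotes constants that may change from line to line.

\begin{df}
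The \emph{matching polytope} $\MM_N$ is the set of vectors $p_e=\Prob(e\in D)$, where $D$ is a random dimer configuration. We put $m_i=1-p(\partial i)$, and $\PP_N\subseteq\MM_N$ is the face where $m=0$. The \emph{entropy} $H(p)$ is the largest Shannon entropy of a random configuration with marginals $p$. We set
\begin{gather*}
F(p)=\sum_ep_e\log\frac1{p_e},\qquad B(p)=\sum_e(1-p_e)\log\frac1{1-p_e},\\
Q(p)=\sum_ep_e^2,\qquad q(p)=\frac{Q(p)}N .
\end{gather*}
The \emph{mean-field entropy} and the \emph{energy} are
\[
\Hmf(p)=F(p)-|p|+\sum_im_i\log\frac1{m_i},\qquad
\mathcal E(p)=\sum_ep_e\log w_e+\sum_im_i\log x_i ,
\]
so that $\Psi=\Hmf+\mathcal E$. On $\PP_N$ we write $\Delta=F-H$; there $\Hmf-H=\Delta-N/2$.
\end{df}

The Gibbs variational principle gives
\begin{equation}\label{eq:gibbs}
\log Z=\max_{p\in\MM_N}\big(H(p)+\mathcal E(p)\big),
\end{equation}
and the maximum is attained at the marginals of the Gibbs measure.

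\begin{rk}
Let $\kl(s,t)=s\log(s/t)-s+t\ge0$. For every $u\in(0,\infty)^N$, the relations $m_i+p(\partial i)=1$ give
\begin{equation}\label{eq:dual}
\Psi(p)=\Theta(u)-\sum_{ij}\kl(p_{ij},w_{ij}u_iu_j)-\sum_i\kl(m_i,x_iu_i),
\end{equation}
where sums over $ij$ run over edges and
\[
\Theta(u)=\sum_{ij}w_{ij}u_iu_j+\sum_i(x_iu_i-1-\log u_i).
\]
This identity links $\Psi$ to the function $\Phi$ of \cite{ACM}; see Section \ref{sec:random}.
\end{rk}

We shall use the increasing function $\gamma(t)=t^2\log(\e/t)\le t$ on $[0,1]$.

\begin{lem}[Removal of the monomers]\label{lem:reduce}
Let $p\in\MM_N$. There are $p^{(k)}\in\PP_{2kN}$ such that, as $k\to\infty$,
\[
(H-\Hmf)(p^{(k)})=k\,(H-\Hmf)(p)+o(k),
\]
$Q(p^{(k)})=kQ(p)+o(k)$ and $\sum_e\gamma(p^{(k)}_e)=k\sum_e\gamma(p_e)+o(k)$.
\end{lem}

\begin{proof}
Take $k$ disjoint copies of $V$ and add $n=kN$ new vertices. A configuration with $r$ dimers on the copies can be completed to a perfect matching, using only edges that meet the new vertices, in $n!/(2^rr!)$ ways. Sample the copies independently from the maximum entropy law and complete uniformly. Let $p^{(k)}$ be the resulting marginals, and put $\bar r=k|p|$.

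An edge from a copy of $i$ to a new vertex has marginal $m_i/n$. An edge between new vertices has marginal $\bar r/\binom n2$. These $O(n^2)$ marginals are $O(1/n)$, which proves the last two claims. Moreover
\[
\Hmf(p^{(k)})=kF(p)+k\sum_im_i\log\frac1{m_i}+n\log n-n-\bar r\log(2\bar r)+O(1).
\]
By Stirling's formula the logarithm of the number of completions is $L(r)+O(\log n)$, where $L(r)=n\log n-n-r\log(2r)+r$ is concave. The chain rule, subadditivity and Jensen's inequality give $H(p^{(k)})\le kH(p)+L(\bar r)+O(\log n)$. The law constructed above attains this bound up to $o(k)$, by the law of large numbers. Subtracting the two expressions proves the first claim.
\end{proof}

\begin{prop}[Upper bound on the entropy]\label{prop:upper}
For every $p\in\MM_N$,
\[
H(p)-\Hmf(p)\le\sum_e\gamma(p_e)\le Nq(p)\log\frac{\e}{q(p)} .
\]
\end{prop}

\begin{proof}
The second inequality is Jensen's, with weights $p_e^2/Q(p)$. For the first, Lemma \ref{lem:reduce} allows us to assume $p\in\PP_N$.

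Take a random perfect matching with marginals $p$, and reveal the partner $\pi(i)$ of each vertex $i$ at an independent uniform time $t_i\in[0,1]$. If $i$ is still uncovered at time $t_i$, then $\pi(i)$ lies in the set $A_i$ of the other uncovered vertices. Compare its conditional law with $p_{ij}/\sum_{k\in A_i}p_{ik}$. The chain rule and Gibbs' inequality bound the entropy by
\[
\sum_i\E\Big[\mathbf 1_{\{t_i<t_{\pi(i)}\}}\log\frac{\sum_{k\in A_i}p_{ik}}{p_{i\pi(i)}}\Big].
\]
Condition on the matching and on $t_i=1-s$. The indicator is one with probability $s$, and in that case each $k\ne i,\pi(i)$ belongs to $A_i$ with probability $s^2$. By Jensen's inequality
\[
H(p)\le2\sum_ep_e\int_0^1s\log\frac{p_e+s^2(1-p_e)}{p_e}\,ds
=F(p)-\frac N2+\sum_e\frac{p_e^2\log(1/p_e)}{1-p_e}.
\]
Finally $\log(1/t)/(1-t)\le\log(\e/t)$.
\end{proof}

For $s,t\in[0,1]$ we have
\begin{equation}\label{eq:gamma}
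\gamma(s)\le\kl(s,t)+\e^4\gamma(t).
\end{equation}
Indeed $\kl(s,t)\ge s$ if $s\ge\e^2t$, and $\gamma(s)\le\e^4\gamma(t)$ otherwise. Combining \eqref{eq:gibbs}, \eqref{eq:dual}, \eqref{eq:gamma} and Proposition \ref{prop:upper}, we obtain
\begin{equation}\label{eq:trial}
\log Z\le\Theta(u)+\e^4\sum_{ij}\gamma(w_{ij}u_iu_j)\qquad\text{whenever all }w_{ij}u_iu_j\le1 .
\end{equation}

\section{Monomer-dimer model with arbitrary weights}\label{sec:main}

In this section we prove the matching lower bound on the entropy and deduce the variational principle.

\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ such that, for every $N$ and every $p\in\MM_N$,
\begin{equation}\label{eq:lower}
H(p)\ge\Hmf(p)-CN\,q(p)^c .
\end{equation}
Furthermore, for all weights $x_i\ge0$, $w_e\ge0$ with $Z>0$, the function $\Psi$ has a unique maximiser $p^*$ on $\MM_N$, and with $q=q(p^*)$,
\begin{equation}\label{eq:main}
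-C\,q^c\le\frac1N\log Z-\frac1N\max_{\MM_N}\Psi\le C\,q\log\frac{\e}{q}.
\end{equation}
\end{thm}

Before the proof we state a consequence for the pure dimer model. The partition function with $x=0$ is the hafnian of $w$. Friedland \cite{Fr} raised the problem of a van der Waerden inequality for hafnians on $\PP_N$. The next result gives its asymptotic form when the entries are small.

\begin{cor}\label{cor:haf}
For every $p\in\PP_N$,
\[
\Big|\log\haf(p)+\frac N2\Big|\le CNq(p)^c .
\]
In particular, let $G$ be a simple $d$-regular graph in which at least $d$ edges leave every set of odd size. Then $G$ has $(d/\e)^{N/2}\exp\big(O(Nd^{-c})\big)$ perfect matchings.
\end{cor}

\begin{proof}
Take $w=p$, $x=0$ and $u=1$, so that $\Psi(p)=\Theta(u)=-N/2$. The lower bound follows from \eqref{eq:gibbs} and \eqref{eq:lower}. The upper bound follows from \eqref{eq:trial}, since we may assume $c<1$. For the graph $G$, the vector equal to $1/d$ on its edges belongs to $\PP_N$ by Theorem \ref{thm:edmonds}, and has $q=1/(2d)$.
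\end{proof}

\begin{rk}
On the complete bipartite graph $K_{n,n}$ with $w=1$ and $x=0$ we have $q=1/(2n)$ and $\log Z-\max\Psi\sim\frac12\log n$. So the upper bound in \eqref{eq:main} has the optimal order.

On $K_n$ with $n$ odd, $w=1$ and $x\downarrow0$, the maximiser is $p_e=m_i=1/n$ and $Z\sim nx\,(n-2)!!$. Letting then $n\to\infty$, we find $\log Z-\max\Psi\to\frac12\log(2/\e)<0$ and $nq\to\frac12$. So $c$ cannot exceed $1$. The odd-set constraints of $\MM_N$ are needed here: without them $\max\Psi$ would stay bounded as $x\downarrow0$.

Our proof gives $c=1/20001$, with no attempt at optimisation. We do not know whether $c=1$ is admissible.
\end{rk}

The main step in the proof of Theorem \ref{thm:main} is the following proposition. Its restriction on the support is removed at the end. Throughout this section $\beta=10^{-4}$, $\eps>0$ is smaller than a suitable absolute constant, and $\delta=\e^{-1/\eps}$.

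\begin{prop}\label{prop:core}
If $p\in\PP_N$ and $|\supp p|\le\eps^2N/\delta$, then
\[
\Delta(p)\le\frac N2+\eps^{-1}Q(p)^\beta N^{1-\beta}+2\eps N .
\]
\end{prop}

The argument has three parts. First we maximise a penalised version of $\Delta$ on a larger space, and show that the maximiser has many edges that can be moved at low cost. Then we show that few odd-set constraints restrict their motion. Finally we find a direction in which the second derivative is positive.

\medskip
\noindent\textbf{The extremal state.}
Suppose that $p$ violates Proposition \ref{prop:core}. A \emph{state} is a pair $(y,z)$ of non-negative vectors supported in $\supp p$, such that $y+z\in\PP_N$ and $\supp y$ is a matching. The states form a compact set. Edges with $y_e>0$, and their ends, are called \emph{active}. The vector $z$ is the reservoir. Put
\[
\mu_i=z(\partial i)=1-y(\partial i),\qquad \theta_{ij}=\frac{z_{ij}}{\mu_i\mu_j},\qquad
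Q=\sum_ez_e\theta_e,\qquad Q_i=\sum_{e\ni i}z_e\theta_e,
\]
where $\theta_e=0$ if $z_e=0$. For an active edge $e=ij$ we write $\mu_e=1-y_e=\mu_i=\mu_j$. Define also
\[
W=\sum_i\omega(1-\mu_i),\qquad\omega(t)=\sqrt{1-t}+\frac\eps4\,t\log\frac1t .
\]
Since $t\log(1/t)\le1-t$, we have $\sqrt{\mu_i}\le\omega(1-\mu_i)\le(1+\eps)\sqrt{\mu_i}$. Finally let
\[
R_0=\Delta(y+z)-|z|-B(y),\qquad\Gamma(Q,W)=\eps^{-1}Q^\beta W^{1-\beta}+\eps W .
\]

The function $Q$ is lower semicontinuous, while $R_0$ and $W$ are continuous. Hence $R_0-\Gamma$ attains its maximum, and \emph{from now on $(y,z)$ is a maximiser}. At the state $(0,p)$ we have $Q=Q(p)$ and $W=N$, so the maximum exceeds $\eps N$.

The function $-(1-t)\log(1-t)$ is subadditive and at most $t$. Thus Theorem \ref{thm:oai} gives $\Delta(y+z)\le2B(y)+2|z|$, and
\[
R_0\le|z|+B(y)=\frac12\sum_i\mu_i\Big(1+\log\frac1{\mu_i}\Big)\le\sum_i\sqrt{\mu_i}\le W .
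\]
It follows that $W>\eps N$ and $\Gamma<W$; in particular $Q>0$. Let $\lambda=\partial_Q\Gamma$ and $\kappa=\partial_W\Gamma$, evaluated at the maximiser. As $\Gamma$ is concave and homogeneous of degree one, it lies below the linear function $\lambda Q+\kappa W$ and touches it at the maximiser. Therefore $(y,z)$ also maximises
\[
R=R_0-\lambda Q-\kappa W
\]
over all states, where $\lambda$ and $\kappa$ are now constants. From the formula for $\Gamma$ and from $\lambda Q+\kappa W=\Gamma<W$ we get
\begin{equation}\label{eq:apriori}
\eps N<W\le2N,\qquad\eps\le\kappa\le1,\qquad\lambda Q\le2\beta\kappa W,\qquad Q\le\eps^{1/\beta}W .
\end{equation}

Next we set aside the part of the reservoir that is not diffuse. Let $\sigma=\eps^6$. First \emph{freeze} every edge with $\lambda\theta_e>\eps^{-3}$. Then, as long as some vertex has unfrozen $z$-mass in $(0,\sigma)$, freeze all its edges. Let $z'$ be the restriction of $z$ to the unfrozen edges, and put
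\[
\mu'_i=z'(\partial i),\qquad f_i=\mu_i-\mu_i',\qquad V'=\{i:\mu_i'>0\}.
\]
Then $\mu'_i\ge\sigma$ on $V'$, and
\begin{equation}\label{eq:frozen}
\sum_if_i\le2\eps^3\lambda Q+2\sigma N\le C\eps^3N .
\end{equation}
An active edge with $y_e<1$ is called \emph{good} if both its ends satisfy
\begin{equation}\label{eq:good}
f_i\le\frac{\mu_i}2\qquad\text{and}\qquad14\,\eps^{-3}f_i+5\lambda Q_i\le\frac\kappa8\sqrt{\mu_i}.
\end{equation}
The ends of a good edge belong to $V'$.

\begin{lem}\label{lem:good}
There are at least $W/6$ good edges.
\end{lem}

\begin{proof}
\textbf{I.} Let $U$ be the set of inactive vertices. Suppose that $e=ij$ lies in $U$ and that $z_e\ge\delta$. Moving the amount $\delta$ from $z_e$ to $y_e$ gives another state. This move leaves $\Delta(y+z)$ unchanged and does not increase $|z|+B(y)$. It increases $Q$ by at most
\[
\big((1-\delta)^{-2}-1\big)(Q_i+Q_j)\le3\delta(Q_i+Q_j).
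\]
It decreases $W$ by at least $\delta/2$, because $\omega(\delta)\le1-\delta/2+\delta/4$. Since $R$ is maximal, $3\lambda(Q_i+Q_j)\ge\kappa/2$. So $e$ meets the set $U'=\{i:Q_i\ge\kappa/(12\lambda)\}$, and $|U'|\le24\lambda Q/\kappa\le48\beta W$.

Now split the sum $|U|=\sum_{i\in U}z(\partial i)$ into three parts. Edges to active vertices contribute at most $\sum_{i\notin U}\mu_i\le W-|U|$. Edges inside $U$ with $z_e<\delta$ contribute at most $2\delta|\supp p|\le2\eps W$. The other edges meet $U'$ and contribute at most $2|U'|$. Hence $2|U|\le(1+2\eps+96\beta)W$, and therefore
\[
\sum_{e\text{ active}}\sqrt{\mu_e}\ge\frac{W-|U|}{2(1+\eps)}\ge0.24\,W .
\]

\textbf{II.} We sum $\sqrt{\mu_i}$ over the vertices that violate \eqref{eq:good}. By Cauchy--Schwarz, \eqref{eq:apriori} and \eqref{eq:frozen}, those violating the first condition contribute at most $(2N\sum_if_i)^{1/2}\le C\sqrt\eps\,W$. Those violating the second contribute at most
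\[
\frac8\kappa\Big(14\,\eps^{-3}\sum_if_i+10\lambda Q\Big)\le\frac8\kappa\big(38\lambda Q+28\eps^3N\big)\le(608\beta+224\eps)W .
\]
Since $0.24-608\beta>1/6$, the sum of $\sqrt{\mu_e}\le1$ over the good edges is at least $W/6$.
\end{proof}

Let $T_{y+z}$ be the space of directions of the smallest face of $\PP_N$ containing $y+z$ (see the appendix).

\begin{lem}\label{lem:tight}
Consider the vectors $v$ supported in $E(V')\cap\supp(y+z)$ such that $v(\partial i)=0$ for all $i$. For these vectors, $v\in T_{y+z}$ is equivalent to at most $C\sigma^{-3}Q$ linear conditions.
\end{lem}

\begin{proof}
By Theorem \ref{thm:edmonds} the conditions are $v(\partial S)=0$, where $S$ runs over a laminar family of odd sets with $(y+z)(\partial S)=1$. The condition depends only on $S\cap V'$, and is automatic if $|S\cap V'|\le1$. Keep one set for each intersection $S\cap V'$ of size at least two. The sets that we keep form a forest under inclusion, and we must bound its size.

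For $A\subseteq V$ write $\mu(A)=\sum_{i\in A}\mu_i$ and $Q[A]=\sum_{e\in E(A)}z_e\theta_e$. We have $2z(E(A))=\mu(A)-z(\partial A)$ and, by Cauchy--Schwarz,
\begin{equation}\label{eq:cs}
Q[A]\ge\frac{2\,z(E(A))^2}{\mu(A)^2}.
\end{equation}

Let $S$ be a leaf of the forest. Since $|S|$ is odd, some $j\in S$ is not covered by an active edge inside $S$. Then $y(\partial S)\ge1-\mu_j$, that is, $z(\partial S)\le\mu_j$. As $S$ contains a vertex of $V'$ other than $j$,
\[
2z(E(S))\ge\mu(S)-\mu_j\ge\max\{\sigma,\mu(S)-1\}\ge\frac\sigma2\,\mu(S).
\]
By \eqref{eq:cs}, $Q[S]\ge\sigma^2/8$. The leaves are disjoint, so there are at most $8\sigma^{-2}Q$ of them. The same bound holds for the sets with two or more children.

The sets with exactly one child form at most $16\sigma^{-2}Q$ chains. In a chain $S_0\subset S_1\subset\cdots$ each difference $S_{t+1}\setminus S_t$ meets $V'$. With $k=\lceil4/\sigma\rceil$, a block $A=S_{t+k}\setminus S_t$ thus has $\mu(A)\ge4$ and $z(\partial A)\le2$. So $2z(E(A))\ge\mu(A)/2$, and $Q[A]\ge1/8$ by \eqref{eq:cs}. Cut every chain into consecutive blocks of $k$ steps and a shorter remainder. All the blocks are disjoint, so there are at most $8Q$ of them. Hence at most $k(8Q+16\sigma^{-2}Q)$ sets have one child.
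\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core}]
\textbf{I. A formula for $R$.} Replace each edge by two parallel copies, with marginals $y_e$ and $z_e$. Let $H(y,z)$ be the maximum entropy of a perfect matching of this multigraph with these marginals. Given the underlying matching, it is optimal to choose the copies independently. Hence
\[
H(y,z)=H(y+z)+F(y)+F(z)-F(y+z).
\]
Put $I=\sum_ez_e\log\theta_e$, so that $F(z)=2B(y)-I$. We obtain
\begin{equation}\label{eq:R}
R=F(y)+B(y)-H(y,z)-|z|-I-\lambda Q-\kappa W .
\end{equation}

\textbf{II. A family of directions.} Let $\zeta=(\zeta_e)$ be a real vector indexed by the good edges. For each good edge $e=ij$ set
\[
\dot y_e=\sqrt{y_e\mu_e}\;\zeta_e,\qquad\rho_i=\rho_j=-\dot y_e/\mu_e,
\]
and set $\dot y=0$ and $\rho=0$ elsewhere. The reservoir must compensate for this motion. On $V'$ define
\[
A_{ij}=\frac{z'_{ij}}{\sqrt{\mu'_i\mu'_j}},\qquad\chi_i=\frac{\mu_i\rho_i}{\sqrt{\mu_i'}} .
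\]
The symmetric matrix $A$ satisfies $\tr A^2\le2\sigma^{-2}Q$, so it has at most $8\sigma^{-2}Q$ eigenvalues below $-1/2$. We require $\chi$ to be orthogonal to the corresponding eigenvectors. Then $(\mathrm{Id}+A)^{-1}\chi$ is defined in the span of the other eigenvectors, where the inverse has norm at most $2$. Put
\[
\phi_i=\frac{[(\mathrm{Id}+A)^{-1}\chi]_i}{\sqrt{\mu_i'}},\qquad\dot z_{ij}=z'_{ij}(\phi_i+\phi_j).
\]
This gives $\dot z(\partial i)=\mu_i\rho_i=-\dot y(\partial i)$ for every $i$. We also require $\dot y+\dot z\in T_{y+z}$.

By Lemma \ref{lem:tight}, the vectors $\zeta$ that meet both requirements form a subspace $L$ of codimension at most $C\sigma^{-3}Q$. For $\zeta\in L$ and small $|t|$, the pair $(y+t\dot y,z+t\dot z)$ is a state and $R$ is smooth in $t$. Denoting by two dots the second derivative at $t=0$, we have $\ddot R\le0$ on $L$.

\textbf{III. The second derivative.} We treat the terms of \eqref{eq:R} in turn. The term $|z|$ is linear, and the second derivative of $F(y)+B(y)$ is $-\|\zeta\|^2$. Let $X_e$ be the indicator of the first copy of $e$ under the law attaining $H(y,z)$, and let $Y_\zeta=\sum_e\zeta_eX_e/\sqrt{y_e\mu_e}$. Theorem \ref{thm:hessian} gives
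\begin{equation}\label{eq:ddH}
-\ddot H\ge2\|\zeta\|^2-\Var Y_\zeta .
\end{equation}

On $\supp z$ put $s_{ij}=\dot z_{ij}/z_{ij}-\rho_i-\rho_j$. Recall that $\dot\mu_i=\mu_i\rho_i$, which implies $\sum_jz_{ij}s_{ij}=-\sum_jz_{ij}\rho_j$. Differentiating $I=\sum_ez_e\log z_e-\sum_i\mu_i\log\mu_i$ and $Q=\sum_{ij}z_{ij}^2/(\mu_i\mu_j)$, we find
\[
\ddot I=\sum_{ij}z_{ij}\,(s_{ij}^2-2\rho_i\rho_j),\qquad
\ddot Q=2\sum_{ij}z_{ij}\theta_{ij}\,(s_{ij}^2-\rho_i\rho_j).
\]
On an unfrozen edge we have $1+2\lambda\theta_{ij}\le3\eps^{-3}$ and $s_{ij}=(\phi_i-\rho_i)+(\phi_j-\rho_j)$. Moreover
\[
\sqrt{\mu_i'}\,(\phi_i-\rho_i)=-[(\mathrm{Id}+A)^{-1}A\chi]_i+\frac{f_i\rho_i}{\sqrt{\mu'_i}},
\]
and $f_i\le\mu_i'$ whenever $\rho_i\ne0$. Therefore
\[
\sum_ez'_es_e^2\le2\sum_{i\in V'}\mu_i'(\phi_i-\rho_i)^2\le16\|A\chi\|^2+4\sum_if_i\rho_i^2 .
\]
On a frozen edge $s_{ij}^2=(\rho_i+\rho_j)^2\le2\rho_i^2+2\rho_j^2$. Finally $-2\sum_{ij}z_{ij}\theta_{ij}\rho_i\rho_j\le\sum_iQ_i\rho_i^2$. Adding these bounds,
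\begin{equation}\label{eq:ddI}
\ddot I+\lambda\ddot Q\le-2\sum_{ij}z_{ij}\rho_i\rho_j+48\,\eps^{-3}\|A\chi\|^2+\sum_i\big(14\,\eps^{-3}f_i+5\lambda Q_i\big)\rho_i^2 .
\end{equation}

By \eqref{eq:good}, the last sum is at most $\frac\kappa4\sum_e\mu_e^{-3/2}\dot y_e^2$, where $e$ runs over the good edges. The concavity of $\omega$ pays for it, since
\begin{equation}\label{eq:ddW}
-\kappa\ddot W=\frac\kappa2\sum_e\Big(\mu_e^{-3/2}+\frac\eps{y_e}\Big)\dot y_e^2
\ge\frac\kappa4\sum_e\mu_e^{-3/2}\dot y_e^2+\frac{\kappa\eps}4\|\zeta\|^2 .
\end{equation}
Here we used $(\mu_e^{-3/2}+\eps/y_e)\,y_e\mu_e\ge\eps(y_e+\mu_e)=\eps$. By \eqref{eq:R}--\eqref{eq:ddW}, on $L$ we have $\ddot R\ge\mathcal Q(\zeta)$, where
\[
\mathcal Q(\zeta)=\|\zeta\|^2-\Var Y_\zeta+2\sum_{ij}z_{ij}\rho_i\rho_j-48\,\eps^{-3}\|A\chi\|^2+\frac{\kappa\eps}4\|\zeta\|^2 .
\]

\textbf{IV. The trace.} The quadratic form $\mathcal Q$ is defined for all $\zeta$, and it is non-positive on $L$. So the number of its positive eigenvalues is at most the codimension of $L$. Each of them is at most $4$, because
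\[
2\sum_{ij}z_{ij}\rho_i\rho_j\le\sum_i\mu_i\rho_i^2=2\sum_ey_e\zeta_e^2 .
\]
Hence $\tr\mathcal Q\le C\sigma^{-3}Q$.

Now evaluate $\mathcal Q$ on the coordinate vector of a good edge $e=ij$. The first two terms cancel, since $\Var X_e=y_e\mu_e$. The third is non-negative, since $\rho_i=\rho_j$. Also $\chi_i^2,\chi_j^2\le2$, so the sum of $\|A\chi\|^2$ over all coordinate vectors is at most $4\tr A^2$. By Lemma \ref{lem:good},
\[
\tr\mathcal Q\ge\frac{\kappa\eps}{24}\,W-C\eps^{-3}\sigma^{-2}Q .
\]
Comparing the two bounds gives $\kappa\eps W\le C\eps^{-18}Q$. By \eqref{eq:apriori} this implies $\eps^2\le C\eps^{1/\beta-18}$, which is false for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
[\emph{Entropy bound}] By Lemma \ref{lem:reduce} it suffices to prove \eqref{eq:lower} on $\PP_N$. Let $\Lambda=\eps^{-2/\beta}$. Distinguishing the cases $q\le\eps^{2/\beta}$ and $q>\eps^{2/\beta}$ shows that $\eps^{-1}q^\beta\le\Lambda q+\eps$. So Proposition \ref{prop:core} gives
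\begin{equation}\label{eq:sparse}
\Delta(p)-\Lambda Q(p)\le\frac N2+3\eps N\qquad\text{if }|\supp p|\le\eps^2N/\delta .
\end{equation}

To remove the restriction, let $g(t)=t/(1+t)$ and let $p$ maximise
\[
J=\Delta-\Lambda Q-\eps N\,g(F/N)
\]
on $\PP_N$. Write $|\supp p|=\tau N/2$, so that $F(p)\le\frac N2\log\tau$. Let $X$ be the indicator vector of the maximum entropy matching with marginals $p$. We average the second derivative of $J$ over the random direction $X-p\in T_p$. By Theorems \ref{thm:hessian} and \ref{thm:oai}, the term $-H$ contributes $\dim T_p\ge(\tau-3)N/2$. The term $F$ contributes $-\sum_{e\in\supp p}(1-p_e)=-(\tau-1)N/2$. The term $Q$ contributes at most $N$. As $g$ is concave and $p$ is a maximiser,
\[
0\ge-N-\Lambda N+\frac{\eps\,(\tau-1)N/2}{(1+\frac12\log\tau)^2}.
\]
Thus $\tau\le C(\Lambda/\eps)^2$. This is a fixed power of $1/\eps$, while $1/\delta=\e^{1/\eps}$, so \eqref{eq:sparse} applies to $p$ when $\eps$ is small. Since $0\le g\le1$, we conclude that everywhere on $\PP_N$
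\[
\Delta\le\frac N2+\Lambda Q+4\eps N .
\]
Given a point with overlap $q$, choose $\eps=q^c$ with $c=\beta/(2+\beta)$, so that $\Lambda q=\eps$. This proves \eqref{eq:lower} for small $q$. For the other values of $q$ use $\Delta\le2B\le N$ and enlarge $C$.

[\emph{Variational principle}] Since $Z>0$, the function $\Psi$ is finite on a non-empty face of $\MM_N$, where it is continuous and strictly concave, and it equals $-\infty$ elsewhere. So $p^*$ exists and is unique. The lower bound in \eqref{eq:main} follows from \eqref{eq:gibbs} and \eqref{eq:lower} at $p^*$.

For the upper bound let $p$ be the Gibbs marginals. Every coordinate $p_e$ or $m_i$ that is positive at $p$ is positive at $p^*$; otherwise the derivative of $\Psi$ at $p^*$ towards $p$ would be $+\infty$. This derivative is non-positive, so expanding $\Psi$ about $p^*$ gives $\Psi(p)\le\Psi(p^*)-\sum_e\kl(p_e,p_e^*)$. By Proposition \ref{prop:upper} and \eqref{eq:gamma},
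\[
\log Z\le\Psi(p)+\sum_e\gamma(p_e)\le\Psi(p^*)+\e^4\sum_e\gamma(p_e^*)\le\Psi(p^*)+\e^4Nq\log\frac\e q .\qedhere
\]
\end{proof}

\section{Monomer-dimer model with random weights}\label{sec:random}

In this section $G_N$ is a simple $d$-regular graph on $\{1,\dots,N\}$, with $d=d_N\to\infty$ at any rate along a sequence of even $N$. We assume that
\begin{equation}\label{eq:oddcut}
\text{at least $d$ edges of $G_N$ leave every set of odd size.}
\end{equation}
Complete graphs and regular bipartite graphs are examples. Every edge of $G_N$ has dimer weight $w/d$, with $w>0$, and $Z_N$ denotes the partition function.

\begin{thm}\label{thm:random}
Let $x_i\ge0$, $i\in\mathbb N$, be i.i.d.\ with an arbitrary law, and let $\Phi$ be given by \eqref{eq:Phi}. Then almost surely
\[
\lim_{N\to\infty}\frac1N\log Z_N=\sup_{\xi>0}\Phi(\xi)\in(-\infty,+\infty].
\]
The limit is finite if and only if $\E[\log^+x]<\infty$. In that case the convergence holds also in $L^1$, and the supremum is attained at the unique positive solution of $\xi^*=w\,\E[1/(\xi^*+x)]$.
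\end{thm}

\begin{proof}
The statements on $\Phi$ are elementary: it is identically $+\infty$ if $\E[\log^+x]=\infty$, and otherwise it is strictly concave with $\Phi'(0+)>0$ and $\Phi'(+\infty)=-\infty$.

[\emph{Upper bound}] We may assume $\E[\log^+x]<\infty$. Take $u_i=1/(\xi^*+x_i)$. These variables are bounded, $w\,\E[u_i]=\xi^*$ and $x_iu_i-1=-\xi^*u_i$. Apply Theorem \ref{thm:mcd} and the Borel--Cantelli lemma to the sum over edges in $\Theta$, and the strong law of large numbers to the sum over vertices. Almost surely
\begin{equation}\label{eq:Theta}
\frac{\Theta(u)}N\to\frac{(\xi^*)^2}{2w}-\frac{(\xi^*)^2}{w}+\E[\log(\xi^*+x)]=\Phi(\xi^*).
\end{equation}
The upper bound now follows from \eqref{eq:trial}, whose error term is $O(N\log d/d)$.

[\emph{Lower bound}] The partition function is increasing in the $x_i$. Rounding them down and using monotone convergence in $\Phi(\xi)$, we may assume that $x$ takes finitely many values. If $x=0$ almost surely, the claim is Corollary \ref{cor:haf}. So let $\pi=\Prob(x>0)>0$, and call a vertex \emph{open} if $x_i>0$ and \emph{closed} otherwise. Below, $c_0>0$ and all other constants depend only on $w$ and on the law of $x$.

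By \eqref{eq:dual} we would like to use $\hat p_{ij}=wu_iu_j/d$. We must modify it to obtain a point of $\MM_N$ with no monomers at closed vertices. Fix a small $\eta>0$. Call a vertex \emph{typical} if each value of $x$ occurs among its neighbours with a frequency within $\eta$ of its probability. A typical vertex has at least $\pi d/2$ open neighbours, and satisfies $\hat p(\partial i)=1-x_iu_i+O(\eta)$.

Let $r_i$ be the graph distance from $i$ to the atypical vertices, and let $\psi_i=\min\{1,\eta(r_i-3)_+\}$. On the edges of $G_N$, let $p^1_e=1/(2d)$ if both ends of $e$ are open, and $p^1_e=1/d$ otherwise. By \eqref{eq:oddcut} and Theorem \ref{thm:edmonds}, $p^1\in\MM_N$. Interpolate between the two vectors:
\[
\tilde p_{ij}=p^1_{ij}+\min\{\psi_i,\psi_j\}\,(\hat p_{ij}-p^1_{ij}).
\]
Since $\psi$ varies by at most $\eta$ along an edge, a closed vertex has $\tilde p(\partial i)=1+O(\eta)$, and $\tilde p(\partial i)=1$ if $r_i\le3$. At each closed vertex with $r_i\ge4$, multiply the edges to its open neighbours by the common factor $1+O(\eta)$ that makes its total equal to $1$. Call the result $p$. It has the following properties:
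\begin{itemize}
\item $c_0/d\le p_e\le C/d$ on $G_N$, and $p_{ij}=p^1_{ij}$ unless $r_i,r_j\ge3$;
\item $m_i=0$ at closed vertices, and $m_i=m_i^1\ge0$ at open atypical vertices;
\item $m_i=(1-\psi_i)m^1_i+\psi_ix_iu_i+O(\eta)\ge c_0$ at open typical vertices.
\end{itemize}

We claim that $p\in\MM_N$ for large $d$. Otherwise some odd set $S$ has $p(\partial S)+m(S)<1$, that is, $p(E(S))>(|S|-1)/2$. Since $p^1\in\MM_N$, some edge $ij\in E(S)$ has $p_{ij}\ne p^1_{ij}$, so $r_i,r_j\ge3$. As $m(S)<1$, the set $S$ contains $O(1)$ open typical vertices. Every $k\in S$ with $r_k\ge2$ therefore has at least $\pi d/2-O(1)$ neighbours outside $S$. As $p(\partial S)<1$, there are only $O(1)$ such $k$. In particular $i$ and $j$ have $O(1)$ neighbours in $S$, and each of them contributes $1-O(1/d)$ to $p(\partial S)+m(S)$. This is a contradiction.

Let $Y$ be the number of vertices with $r_i\le1/\eta+5$. In \eqref{eq:dual} the $\kl$ terms at each of these vertices sum to $O(1)$, and those at any other vertex sum to $O(\eta)$. As $q(p)=O(1/d)$, \eqref{eq:gibbs} and \eqref{eq:lower} give
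\[
\log Z_N\ge\Theta(u)-C(\eta N+Y+Nd^{-c}).
\]
By Hoeffding's inequality, $\E[Y]\le CNd^{1/\eta+6}\e^{-2\eta^2d}$. Along those $N$ with $d\ge\log^2N$, this is summable. Along the others, changing one $x_i$ changes $Y$ by at most a power of $\log N$, and Theorem \ref{thm:mcd} applies. In both cases $Y=o(N)$ almost surely. Use \eqref{eq:Theta} and let $\eta\to0$.

[\emph{Convergence in $L^1$}] Keeping only the perfect matchings gives $\log Z_N\ge-CN$, by Corollary \ref{cor:haf}. Also $Z_N\le(1+w/d)^{Nd/2}\prod_i\max\{x_i,1\}$. Hence $\frac1N\log Z_N$ is uniformly integrable when $\E[\log^+x]<\infty$.
\end{proof}

\begin{rk}
Theorem \ref{thm:random} contains the convergence theorem of \cite{ACM}. Replacing $w/(N-1)$ by $w/N$ changes $\log Z_N$ by $O(1)$. For odd $N$ one uses $Z_{K_N}\ge x_1Z_{K_N-1}$, where $K_N-1$ is the complete graph with the vertex $1$ deleted; the upper bounds do not require \eqref{eq:oddcut}.

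Condition \eqref{eq:oddcut} cannot simply be dropped. If $\Prob(x=0)>0$ and $G_N$ is a disjoint union of odd cliques of slowly growing size, then $Z_N=0$ with high probability.
\end{rk}

Randomness in the dimer weights affects the pressure only through their mean.

\begin{cor}
Give the edges of $G_N$ the weights $w_e/d$, where the $w_e$ are i.i.d.\ with mean $w$, take values in a fixed compact subset of $(0,\infty)$, and are independent of the $x_i$. Then $\frac1N\log Z_N\to\sup\Phi$ almost surely.
\end{cor}

\begin{proof}
Let $Z(t)$ be the partition function with weights $w_e(t)/d$, where $w_e(t)=w+t(w_e-w)$ and $0\le t\le1$. Then $\log Z(t)=\log Z(0)+O(N)$, which settles the case $\sup\Phi=\infty$.

In the other case fix a realisation of the $x_i$ for which Theorem \ref{thm:random} and \eqref{eq:Theta} hold. Let $p$ be the Gibbs marginals at time $t$. By \eqref{eq:dual} and Proposition \ref{prop:upper},
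\[
\sum_{ij}\kl\big(p_{ij},w_{ij}(t)u_iu_j/d\big)=O(N).
\]
So the edges with $p_e\ge d^{-1/2}$ have total marginal $O(N/\log d)$, and $Q(p)=O(N/\log d)$.

We have $\partial_t\log Z(t)=\sum_e(w_e-w)\,p_e/w_e(t)$. Here $p_e/w_e(t)=1/(w_e(t)+a_e)$, where $a_e\in[0,\infty]$ does not depend on $w_e$. Replacing $w_e(t)$ by $w$ changes this ratio by $O(p_e^2)$, and makes the corresponding term centred. Hence $\E[\log Z(1)]=\log Z(0)+o(N)$, the expectation being over the dimer weights. Finally, changing all the dimer weights at one vertex changes $\log Z(1)$ by $O(1)$. Theorem \ref{thm:mcd}, with the edges grouped by their smaller end, and the Borel--Cantelli lemma complete the proof.
\end{proof}

\section*{Appendix}
\renewcommand{\thethm}{A\arabic{thm}}
\setcounter{thm}{0}

We collect here the known results used above. For a point $p$ of a perfect matching polytope, $T_p$ is the linear space of the vectors $v$ such that $p+tv$ stays in the polytope for all small $|t|$.

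\begin{thm}[Matching polytope and its faces]\label{thm:edmonds}
A vector $p\ge0$ belongs to $\MM_N$ if and only if $m_i\ge0$ for all $i$ and $p(\partial S)+m(S)\ge1$ for every set $S$ of odd size. The last inequality is equivalent to $p(E(S))\le(|S|-1)/2$.

For $p\in\PP_N$ there is a laminar family $\mathcal L$ of odd sets with $p(\partial S)=1$ such that
\[
T_p=\{v:\ \supp v\subseteq\supp p,\ \ v(\partial i)=0\ \ \forall\,i\in V,\ \ v(\partial S)=0\ \ \forall\,S\in\mathcal L\}.
\]
\end{thm}

Laminar means that any two sets are nested or disjoint. The first statement is due to Edmonds \cite{Ed}. The second is the standard uncrossing lemma; see \cite[Lemma 2.2]{ST}.

\begin{thm}[Hessian of the entropy]\label{thm:hessian}
On the perfect matching polytope of a loopless multigraph, $H$ is continuous, and it is smooth on the relative interior of each face. Let $X$ be the indicator vector of the maximum entropy matching with marginals $p$, and let $\Sigma$ be its covariance matrix. Then $X-p\in T_p$, the range of $\Sigma$ is $T_p$, and for all $v\in T_p$ and all vectors $\ell$,
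\[
-\frac{d^2}{dt^2}\Big|_{t=0}H(p+tv)=\langle v,\Sigma^{-1}v\rangle\ge2\langle\ell,v\rangle-\Var\langle\ell,X\rangle .
\]
\end{thm}

This is Legendre duality for the exponential family on the vertices of the face; see \cite[Chapter 3]{WJ} and \cite{OAI}.

\begin{thm}[A priori bounds]\label{thm:oai}
For every $p\in\PP_N$ one has $F(p)-H(p)\le2B(p)$ and $\dim T_p\ge|\supp p|-3N/2$.
\end{thm}

Slightly stronger forms of both bounds are proved in \cite{OAI}. The second also follows from Theorem \ref{thm:edmonds}.

\begin{thm}[Bounded differences]\label{thm:mcd}
Let $f$ be a function of $n$ independent random variables, and suppose that changing one of them changes $f$ by at most $a$. Then $\Prob(|f-\E f|\ge t)\le2\exp(-2t^2/(na^2))$ for all $t>0$.
\end{thm}

A proof is given in \cite{McD}.

\end{document}
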